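# Splitting cohomological field theories, and the blow-up formula in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cohomological field theory with unit splits, after an $R$-matrix action, along any decomposition of its Frobenius algebra. Semisimplicity is not assumed. The proof is algebraic and gives Givental–Teleman reconstruction in the Chow ring for homogeneous semisimple theories. We then prove a formula for the Gromov–Witten invariants of an arbitrary smooth blow-up in all genera. It follows that the Virasoro conjecture holds for $\mathrm{Bl}_ZX$ if and only if it holds for $X$ and $Z$.

## 0. Introduction

Pandharipande [P] studied how the Toda equations determine the Gromov–Witten theory of $\mathbf P^1$ in all genera. He observed that these equations seem particular to $\mathbf P^1$, whereas the Virasoro constraints make sense for every target. This paper concerns the all-genus structure for general targets.

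### Previous results

Okounkov and Pandharipande proved the Toda equation, and the Virasoro constraints for curves [OP]. The main general result is the Givental–Teleman theorem [G1, T], which expresses a *semisimple* cohomological field theory through copies of the theory of a point. Its proof uses the stable topology of mapping class groups. Whether it holds in Chow is Question 4 of [BJP].

Without semisimplicity, general decomposition theorems have been confined to genus zero [HM, HYZZ]. Iritani [I1] proved the genus-zero blow-up formula, on which the theory of atoms [KKPY] rests. In higher genus, blow-ups have been treated by recursive algorithms [MP, HLR, F].

Beyond semisimple targets and curves, the Virasoro constraints are known to pass from a base to a toric bundle [CGT]. Recent preprints treat complete intersections [O1], projective bundles [O2], and certain degenerations and Enriques surfaces [GWY].

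### New results

The notation is defined in §1 and §4.

**Theorem 1 (splitting).** *Let $\Omega$ be a field theory with unit over any $\mathbf Q$-algebra, with values in cohomology or in Chow. If its Frobenius algebra is a product $V_1\times\dots\times V_s$, then*
$$\Omega=R.(\Omega^1\oplus\dots\oplus\Omega^s)$$
*for an $R$-matrix $R$ and field theories with unit $\Omega^i$ on $V_i$.*

**Theorem 2 (reconstruction in Chow).** *A homogeneous semisimple Chow field theory with unit over $\mathbf C$ equals $R.\omega$, where $\omega$ is its degree-zero part and $R$ is Givental's $R$-matrix. In particular, Witten's $r$-spin class is tautological in Chow for every $r$.*

Let $Z\subset X$ be smooth connected complex projective varieties, with $Z$ of codimension $r\ge2$. Put $\tilde X=\mathrm{Bl}_ZX$, $Y_0=X$ and $Y_1=\dots=Y_{r-1}=Z$. Iritani constructs a change of variables $\tilde\tau\mapsto(\tau_j)$ and an isomorphism $\Psi=(\Psi_j)$ of quantum $D$-modules. They are computed from classical data and the genus-zero invariants of $X$ and $Z$.

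**Theorem 3 (blow-up formula).** *In every genus, and with arbitrary insertions,*
$$\Omega^{\tilde X}_{\tilde\tau}\ \doteq\ \Psi^\sharp\bigoplus_{j=0}^{r-1}\Omega^{Y_j}_{\tau_j}[\Psi_j1].$$
*Here $\doteq$ means equality of integrals against all monomials in $\psi$-classes. Equivalently, up to a scalar, the total ancestor potentials satisfy*
$$\mathcal A_{\tilde X}(\tilde\tau)=\widehat{\Psi^{-1}}\Big(\mathcal A_X(\tau_0)\prod_{j=1}^{r-1}\mathcal A_Z(\tau_j)\Big).$$

**Corollary 4.** *The Virasoro conjecture holds for $\tilde X$ if and only if it holds for $X$ and $Z$. Hence its validity is a birational invariant in dimension at most three, and it holds for every smooth projective rational threefold. The general conjecture is equivalent to its case of rational varieties.*

For inhomogeneous semisimple theories, Theorem 1 reduces the question of [BJP] to rank one. We do not settle that case.

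Theorem 1 rests on a relative form of the nilpotence theorem of Voevodsky and Voisin [V]. The proof of Theorem 3 is independent of it. We localize on Iritani's master space and use field automorphisms to exchange summands. A related continuation between spectral branches is applied to the Virasoro equations in [O2]. Here we transport the invariants themselves.

## 1. Graph sums

Koszul signs are suppressed. Degrees are complex degrees, although $H^k$ has its usual meaning. We always take $n\ge1$; unmarked classes are recovered by the dilaton equation.

Let $V$ be a finitely generated projective supermodule with a perfect even symmetric pairing $\eta$. A *field theory with unit* is a collection of symmetric multilinear classes $\Omega_{g,n}(v_1,\dots,v_n)$ on $\overline M_{g,n}$. Their pullbacks under gluing maps are given by contraction with $\eta^{-1}$, and
$$\Omega_{g,n+1}(v,1)=\pi^*\Omega_{g,n}(v),\qquad \Omega_{0,3}(a,b,1)=\eta(a,b).$$
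The product is defined by $\eta(ab,c)=\Omega_{0,3}(a,b,c)$. The degree-zero part $\omega_{g,n}(v)$ depends only on $v_1\cdots v_n$.

Call $A(z):V\to V'[[z]]$ *unitary* if $A(0)$ is invertible and $\eta'(A(-z)a,A(z)b)=\eta(a,b)$. Put
$$b_A(z,w)=\frac{\eta'^{-1}-(A(z)\otimes A(w))\eta^{-1}}{z+w}.$$
For a collection of classes $\Theta$ on $V'$, let $A^\sharp\Theta$ be the usual sum over stable graphs, with $\Theta$ at vertices, $A(\psi_i)v_i$ at legs and $b_A(\psi,\psi')$ at edges.

For $T\in zV'[[z]]$, the translation of $\Theta$ is
$$(T\Theta)_{g,n}(v)=\sum_m\frac1{m!}\pi_*\Theta_{g,n+m}(v,T(\psi),\dots,T(\psi)).$$
Write $\Theta[u]$ for the translation by $z(1-u(z))$. Translations add, and [PPZ1, §2]
$$(A'A)^\sharp=A^\sharp A'^\sharp,\qquad T(A^\sharp\Theta)=A^\sharp((AT)\Theta).\tag{1.1}$$
In [PPZ1], $T$ is divisible by $z^2$. A formal linear term is also allowed: a genus-zero vertex with $l$ translation points and at most two other special points has dimension less than $l$, so it still contributes zero.

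An *$R$-matrix* is a unitary endomorphism with $R(0)=1$. With $A=R^{-1}$, the formula $R.\Omega=A^\sharp\Omega[A1]$ defines a group action on field theories with unit. It preserves $\omega$.

## 2. The splitting theorem

### An Abel–Jacobi relation

For $g\ge1$, let $\Delta_{ij}$ be the sum of the boundary divisors with a rational tail containing the markings $i$ and $j$. It is pulled back from $\overline M_{g,\{i,j\}}$.

**Lemma 5.** *For $n\ge2$ and $N=5g$, the class $\prod_{j=n+1}^{n+N}(\Delta_{1j}-\Delta_{2j})$ vanishes in the rational Chow ring of the rational-tails locus $M^{rt}_{g,n+N}$.*

*Proof.* The stack $S=M^{rt}_{g,2}$ has dimension $3g-1$. It carries a smooth curve $C$ with two sections $x_1,x_2$, which may meet. Our class is pulled back from $\prod_j\mathrm{pr}_j^*(x_1-x_2)$ on the fibre power $C^N$. After adding level structure, we may assume that $S$ is a smooth quasi-projective variety.

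This class is symmetric, so it suffices to show that its pushforward to $\mathrm{Sym}^NC$ vanishes. The pushforward is
$$\alpha=\sum_{l=0}^N(-1)^l\binom Nl[s_l],$$
where $s_l$ is the section $(N-l)x_1+lx_2$.

The Abel–Jacobi map $a:\mathrm{Sym}^NC\to J$ based at $x_1$ is a projective bundle. A relative hyperplane class $\xi$ is given by the divisors containing $x_1$. It therefore suffices to show that $a_*(\xi^i\alpha)=0$ for all $i$. We have
$$a_*(\xi^i[s_l])=(s_l^*\xi)^i\cdot[l]_*[\mathcal O(x_2-x_1)],$$
where $[l]$ is multiplication by $l$ on $J$.

The class $s_l^*\xi\in CH^1(S)$ is affine-linear in $l$. By [DM, Theorem 3.1], the operator $[l]_*$ is polynomial in $l$ of degree at most $2g$. So the displayed class is polynomial in $l$ of degree at most $(3g-1)+2g<N$. Its $N$-th finite difference is zero. ∎

### Proof of Theorem 1

By iteration we may take $s=2$. Let $e,e'$ be the units of $V_1,V_2$. Consider tuples whose entries each lie in $V_1$ or $V_2$, and call a tuple *mixed* if both occur. Mixed classes vanish in degree zero.

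Suppose that all mixed classes vanish in degrees less than $k$, where $k>0$. Let $\Theta_{g,n}(v)$ be the degree-$k$ part of $\Omega_{g,n}(v)$ for mixed $v$. We will kill $\Theta$ by an $R$-matrix congruent to $1$ modulo $z^k$. Since $V_1\perp V_2$, we have:

$(*)$ On a separating boundary divisor, a mixed class is a sum of products, each having a mixed factor.

**Genus zero.** If $k$ is not an integer, there is nothing to do. Otherwise put $f=\int_{\overline M_{0,k+3}}\Omega_{0,k+3}$. Take $a,b\in V_1$, $c,d\in V_2$, and a $k$-tuple $w$. Integrate $\Theta_{0,k+4}(a,b,c,d,w)$ against the WDVV relation. By $(*)$, only divisors with a three-pointed factor contribute. Since $ac=bd=0$, we obtain
$$f(ab,c,d,w)=-f(a,b,cd,w).$$
In particular,
$$f(a,c,d,w)=-f(a,e,cd,w),$$
$$f(a,b,c,w)=-f(ab,c,e',w)=f(ab,e,c,w).$$
Thus every mixed value of $f$ is, up to sign, of the form $f(a,e,\dots,e,c)$.

Act by $R=\exp(-\mathsf rz^k)$, where $\mathsf r$ is off-diagonal and $\mathsf r^*=(-1)^{k+1}\mathsf r$. The component $\mathsf r:V_2\to V_1$ is arbitrary. Nothing changes below degree $k$. In degree $k$ the change consists of leg, translation and one-edge terms, with $\omega$ at the vertices.

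On $(a,e,\dots,e,c)$, each of these terms has a mixed vertex, except the leg term at $c$. Since $\int_{\overline M_{0,k+3}}\psi^k=1$,
$$f(a,e,\dots,e,c)\ \text{ changes by }\ \eta(a,\mathsf rc).\tag{2.1}$$
We can therefore arrange that $\Theta_{0,n}=0$ for $n\le k+3$.

For larger $n$, induction and $(*)$ show that $\Theta_{0,n}$ vanishes on every boundary divisor. Its degree is less than $n-3$. The Chow and cohomology rings of $\overline M_{0,n}$ agree and are generated by boundary divisors [Ke]. Poincaré duality gives $\Theta_{0,n}=0$.

**Higher genus.** Let $g\ge1$, and assume that $\Theta$ vanishes in lower genus. By gluing, $\Theta_{g,n}$ vanishes on every boundary divisor that is not of rational-tail type. On the divisor with a rational tail carrying the markings $I$, property $(*)$ shows that it is the pullback of $\Theta_g(v_{I^c},\prod_{i\in I}v_i)$ from the genus-$g$ factor.

Let $v_1\in V_1$ and $v_2\in V_2$, and let $\pi$ forget the marking $n+1$. Then
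$$\pi_*\big(\Delta_{i,n+1}\Theta_{g,n+1}(v,e)\big)=\Theta_{g,n}(v_1,\dots,ev_i,\dots,v_n).$$
Indeed, if a tail has further markings, then $\pi$ has positive-dimensional fibres on its genus-zero factor, and the tail contributes zero.

Subtracting the case $i=2$ from the case $i=1$ gives $\Theta_{g,n}(v)$. Iterating with the projection formula gives
$$\Theta_{g,n}(v)=\pi_*\Big(\Theta_{g,n+N}(v,e,\dots,e)\prod_{j=n+1}^{n+N}(\Delta_{1j}-\Delta_{2j})\Big).$$
By Lemma 5 and excision, the product is pushed forward from boundary divisors that are not of rational-tail type. The class $\Theta_{g,n+N}$ vanishes on them. Hence $\Theta_{g,n}(v)=0$.

The product of the successive $R$-matrices converges $z$-adically and kills all mixed classes. The restrictions of the resulting theory to $V_1$ and $V_2$ satisfy the axioms, with units $e$ and $e'$. ∎

## 3. Reconstruction in Chow

A theory is *homogeneous* if there are $E\in V$, $d\in\mathbf C$ and a skew-adjoint $\mu$ with $\mu1=-\frac d21$ such that
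$$\deg\Omega_{g,n}+\pi_*\Omega_{g,n+1}(\cdot,E)-\Big(\sum_i\mu^{(i)}+\frac d2(2g-2+n)\Big)\Omega_{g,n}=0.\tag{3.1}$$
Here $\deg$ multiplies a class by its degree, and $\mu^{(i)}$ acts on the $i$-th input. This is the usual Euler condition. Let $U$ be multiplication by $E$. Givental's $R$-matrix is the unique solution of
$$[R_{m+1},U]=(m+\mu)R_m,\qquad R_0=1\tag{3.2}$$
(see [T, PPZ1]).

*Proof of Theorem 2.* By Theorem 1, $\Omega=A^\sharp\Theta[A1]$, where $A(0)=1$ and $\Theta$ is a sum of rank-one theories with unit. We write each term of (3.1) as a first variation of this expression.

(a) The term $\deg\Omega$ is the variation $\delta A=z\partial_zA$, $\delta\Theta=\deg\Theta$.

(b) The last term is the variation $\delta A=-A\mu$. The edges do not change, because $\mu$ is skew. The change $\delta(A1)=\frac d2A1$ gives the scalar term, by the dilaton equation.

(c) The middle term is the variation $\delta A=[U,A]/z$. To see this, forget the leg $A(\psi)E$. We have $\pi_*\Theta(\cdot,E)=0$, since $E$ is a combination of the units of the summands.

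If the vertex stays stable, $(A-1)E$ varies the translation $T=z(1-A1)$. The constant part $E$ replaces each other insertion $f(z)$ in turn by $U(f(z)-f(0))/z$. Thus
$$\delta T=(A-1)E+UT/z=-z\,\delta A\,1.$$
Otherwise a trivalent genus-zero vertex is contracted, and it contributes to a leg or an edge. Regard $b=b_A$ as the endomorphism $(1-A(z)A(w)^*)/(z+w)$. The total variation of a leg is
$$U(A-1)/z+b(z,0)U=\delta A.$$
The total variation of an edge is
$$U\frac{b(z,w)-b(0,w)}z+\frac{b(z,w)-b(z,0)}wU+b(z,0)Ub(0,w).$$
On expansion this equals $-(\delta A(z)A(w)^*+A(z)\delta A(w)^*)/(z+w)$, which proves (c).

So (3.1) says that the variation $\delta A=\mathsf rA$, $\delta\Theta=\deg\Theta$ vanishes, where
$$\mathsf r(z)=\big(z\partial_zA+[U,A]/z-A\mu\big)A^{-1}.$$
We have $\mathsf r(z)+\mathsf r(-z)^*=0$, so the diagonal entries of $\mathsf r$ in the idempotent basis are odd in $z$. For a diagonal $R$-matrix $D$, replacing $(A,\Theta)$ by $(DA,D.\Theta)$ changes $\mathsf r$ to $D\mathsf rD^{-1}+z\partial_z\log D$. We may therefore assume that $\mathsf r$ is off-diagonal.

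Suppose that $k$ is least such that $\mathsf r_k\ne0$ or $k\Theta^{(k)}\ne0$, where $\Theta^{(k)}$ is the degree-$k$ part. In degree $k$, the variation is $k\Theta^{(k)}$ plus the action of $\mathsf r_kz^k$ on $\omega$. Its mixed part gives $\mathsf r_k=0$ by the calculation (2.1), which also applies when $k=0$. Then $k\Theta^{(k)}=0$, a contradiction. Hence $\Theta=\omega$ and $\mathsf r=0$. The latter equation is (3.2) for $R=A^{-1}$.

Witten's class is a Chow field theory with unit [PV]. Its shift to a semisimple point is homogeneous, and Witten's class is a graded piece of the shifted class [PPZ1]. So it is tautological, and the formula for it in [PPZ2] holds in Chow. ∎

## 4. Preliminaries for the blow-up formula

### Gromov–Witten classes

Curve classes are taken modulo torsion. Given multiplicative Novikov weights $\mathrm{wt}(\beta)$, put
$$\Omega^Y_{\tau,g,n}(v)=\sum_{\beta,m}\frac{\mathrm{wt}(\beta)}{m!}\,\mathrm{st}_*\Big(\prod_{i\le n}\mathrm{ev}_i^*v_i\prod_{i>n}\mathrm{ev}_i^*\tau\cap[\overline M_{g,n+m}(Y,\beta)]^{\rm vir}\Big).$$
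The $\beta$-term is $\mathrm{wt}(\beta)e^{\tau\cdot\beta}$ times a polynomial in the $H^{>2}$-part of $\tau$.

If the $H^0$-part of $u(0)$ is $1$, the $\beta$-term of $\Omega^Y_\tau[u]$ is a finite sum, by dimension. The dilaton equation $\Omega[cu]=c^{2-2g-n}\Omega[u]$ then defines it whenever this $H^0$-part is invertible. It is a rational function of $u$.

The fundamental solution
$$M_Y(\tau)v=v+\sum_a\Big\langle\!\Big\langle v,\frac{\phi_a}{-z-\psi}\Big\rangle\!\Big\rangle_{0,\tau}\phi^a$$
is a unitary series in $1/z$, with $M1=1-\tau/z+\cdots$. Let $\partial$ be a derivation with $\partial\,\mathrm{wt}(\beta)=(\xi\cdot\beta)\mathrm{wt}(\beta)$, where $\xi\in H^2(Y)$ may be zero. Then
$$z\partial M=\xi M-MU_\partial,\qquad U_\partial=(\xi+\partial\tau)*_\tau.\tag{4.1}$$
A map $A$ between two such families is *flat* along $\partial$ if
$$z\partial A=U'_\partial A-AU_\partial.\tag{4.2}$$

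Let $\mu$ be degree minus $\frac12\dim Y$, and let $E=c_1+\sum(1-\deg\phi_a)\tau^a\partial_a$ be the Euler field. The dimension, divisor and dilaton equations give
$$(z\partial_z+E)M+[\mu,M]=-c_1M/z,\tag{4.3}$$
and show that $\Omega^Y_\tau[u]$ is killed by
$$\mathcal H=\deg+E-\big((z\partial_z+\mu)u\big)\cdot\partial_u-\sum_i\mu^{(i)}.$$
The Leibniz rule on graphs gives the following.

**(H)** Suppose that $\tau\mapsto\tau'$ preserves Euler fields and that $(z\partial_z+E)A=A\mu-\mu'A$. If $\mathcal H$ kills $\Theta(\tau',u')$, then it kills $A^\sharp\Theta(\tau',Au)$.

Graph sums, translations and $\mathcal H$ all respect $\doteq$.

### Iritani's theorem

Let $\iota:Z\to X$ be the inclusion, $N$ its normal bundle, $\rho=c_1(N)$, and $D\subset\tilde X$ the exceptional divisor. Write $Q^\beta$ for the Novikov monomial of the image of $\beta$ in $X$. Let $\zeta_1,\dots,\zeta_{r-1}$ be the roots of $\zeta^{r-1}=-q$. The weights in Theorem 3 are
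$$Q^\beta q^{-D\cdot\beta}\text{ on }\tilde X,\qquad Q^\beta\text{ on }Y_0,\qquad Q^\beta\zeta_j^{-\rho\cdot\beta}\text{ on }Y_j\quad(j\ge1).$$

We use the following results from [I1, Theorem 5.18 and §5.8] and [I2]. We have replaced $z$ by $-z$ and absorbed Iritani's constants $h_{Z,j}$ into the weights.

**(Ir1)** The $\tau_j$ and $\Psi_j$ are homogeneous power series in $Q,\tilde\tau$ (and $z$) over $\mathbf C[q^{\pm1/(2r-2)}]$, with $\deg q=r-1$. The map $\tilde\tau\mapsto(\tau_j)$ is a formal isomorphism preserving Euler fields. The map $\Psi$ is unitary and intertwines the quantum connections in the $\tilde\tau,Q,q,z$ directions. All these maps are equivariant for the Hodge circle action.

**(Ir2)** At $Q=\tilde\tau=0$ we have $\tau_0\in H^{\ge4}(X)$, and $\Psi_0$ is $H^*(X)$-linear. For $j\ge1$ we have $\tau_j\in(r-1)\zeta_j+H^{\ge4}(Z)$, and $\Psi_j$ is restriction to $D$ followed by an $H^*(Z)$-linear map.

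The linearity statements are read off from the initial conditions displayed in [I2, §3]. There, $\Psi_j(\gamma)$ for $j\ge1$ is an $H^*(Z)$-linear Fourier transform of a polynomial. This polynomial is obtained by writing $\gamma|_D$ in the basis $1,p,\dots,p^{r-1}$, with $p=c_1(\mathcal O_D(1))$, and putting $p=-\lambda$.

### Localization

Let $\mathbf C^*$ act on a smooth projective variety $W$ with fixed locus $F$. Set the equivariant parameter to $1$, and identify $H_W=H^*_{\mathbf C^*}(W)|_{\lambda=1}$ with $H^*(F)$. On $F$, multiply the Novikov weights by $\prod_ww^{-c_1(N_w)\cdot\beta}$, where $N_w$ is the weight-$w$ part of the normal bundle. The coefficients of $M_W(\theta)$ are rational in $z$; expand them at $z=0$.

**Proposition 6.** *There are a formal change of variables $\sigma(\theta)\in H^*(F)$ and a unitary $A$ such that*
$$\Gamma M_W(\theta)=M_F(\sigma)A,\qquad \Omega^W_\theta[u]\doteq A^\sharp\Omega^F_\sigma[Au].$$
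*Here $u-1$ is formal. The operator $\Gamma$ is multiplication by a characteristic class $e^{-c/z}\Gamma_+(z)$, where $c\in H^{\ge4}(F)$ and $\Gamma_+$ is a power series with $\Gamma_+(0)=e(N_{F/W})^{-1/2}$. In particular $A$ is flat, by (4.1).*

*Proof.* We follow Givental's argument, as in [CGT].

In a fixed stable map, call the one-dimensional connected components of the preimage of $F$ *vertices*. The rest of the curve consists of *links*, which are chains of covers of orbit closures. A node joining a vertex to a link has nonzero smoothing weight. So this decomposition is locally constant on the fixed locus.

By the normalization sequence, the contribution to virtual localization [GP] factors at these nodes. A vertex carries the inverse-Euler-twisted theory of $F$. A node carries $\eta^{-1}/(\nu-\psi)$, where $\nu$ is the equivariant tangent class of the link and $\psi$ is the cotangent class of the vertex. The contribution of a link does not depend on the rest of the curve.

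Forget the $\theta$-markings and stabilize. Each special point of a surviving vertex carries one of the following:

- a $\theta$-marking, or a tree with only $\theta$-markings;
- the $i$-th marking, or a tree containing it;
- a genus-zero bridge to a surviving vertex.

Summing these contributions gives power series $t(z)$, $a(z)v_i$ and $b(z,w)$, independent of $g$ and $n$. They are inserted as descendants at the surviving vertices.

To identify them, localize
$$-zM_W1=-z+\theta+\sum_a\big\langle\!\big\langle\phi_a/(-z-\psi)\big\rangle\!\big\rangle\phi^a.$$
If the distinguished marking ends a link, it contributes the factor $1/(\nu-z)$. If it lies on a vertex, its contribution is polar in $z$. Therefore $-zM_W1$ is the point of the twisted Lagrangian cone with nonnegative part $t(z)-z$.

By [G2], the tangent space there is $M'H_W[[z]]$, where $M'$ is the twisted fundamental solution at some point $\sigma'$. Differentiating in $\theta$ gives $M_W=M'A'$, with $A'$ a unitary power series, and $a=[M_W]_+$.

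Let $Pf$ be the tangent vector with nonnegative part $f$, so that $[M'^{-1}f]_+=M'^{-1}Pf$. The genus-zero two-point series of $W$ is $b_{M_W}$. Localize it, and separate the case in which both markings lie on one vertex. This gives
$$b_{M_W}=b_{M'}+(P\otimes P)b,\qquad\text{so}\qquad(P\otimes P)b=(M'\otimes M')b_{A'}.$$

The ancestor–descendant relation [KM] at $\sigma'$ replaces a descendant $f$ by the ancestor $[M'^{-1}f]_+$. It thus turns $a$, $b$ and $t-\sigma'$ into $A'$, $b_{A'}$ and $z(1-A'1)$. Hence $\Omega^W_\theta=A'^\sharp\Omega^{\rm tw}_{\sigma'}[A'1]$.

Finally, quantum Riemann–Roch [CG, Theorem 1] says that the twisted descendant potential is a scalar multiple of $\widehat{\Gamma^{-1}}$ applied to the untwisted one. Its divisor term accounts for our change of weights. In ancestor form [CG, Appendix 2; G1], this reads
$$\Gamma M'=M_F(\sigma)A'',\qquad\Omega^{\rm tw}_{\sigma'}[u]\doteq A''^\sharp\Omega^F_\sigma[A''u].$$
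Put $A=A''A'$ and use (1.1). Modulo Novikov variables, $\sigma=\theta+c$. ∎

### A rigidity lemma

Let $Y$ be $X$ or $Z$, and let $K\supset\mathbf C$ be a field. Use weights $\chi(\beta)Q^\beta$ with $\chi(\beta)\in K^\times$, and work over $K[[Q,\theta]]$. A superscript $\circ$ denotes the value at $Q=\theta=0$.

**Lemma 7.** *Let $\tau,\tau'\in H^*(Y)$ be two families such that $\tau^\circ$ and $\tau'^\circ$ have no $H^2$-part. Assume that $\tau-\tau^\circ$ is part of a coordinate system. Let $B$ be a unitary map from the first family to the second, flat in the $Q$ and $\theta$ directions, such that $B^\circ$ is $H^*(Y)$-linear.*

*Then $G=B^\sharp\Omega^Y_{\tau'}[Bu]$ depends only on $Q,\tau,u$. If $\mathcal HG\doteq0$, then $G\doteq\Omega^Y_\tau[u]$.*

*Proof.* Neither the classes nor $B$ depend on the $H^0$-coordinate. So we may assume that $\tau^\circ,\tau'^\circ\in H^{\ge4}$.

Put $C=M(\tau')BM(\tau)^{-1}$. By (4.1) and (4.2), $C$ is independent of $\theta$, and its $Q^\beta$-coefficient satisfies $z(\xi\cdot\beta)C_\beta=[\xi,C_\beta]$ for $\xi$ ample on $X$. Since $\operatorname{ad}\xi$ is nilpotent,
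$$C=C^\circ=e^{(\tau^\circ-\tau'^\circ)/z}B^\circ.$$
The Birkhoff factorization of $CM(\tau)$ determines $B$ and $\tau'$. This proves the first claim.

The operator $C$ is multiplication by a class whose terms have nonnegative degree, where $\deg z=1$. By unitarity, its degree-zero term is $\pm1$. Replacing $B$ by $-B$ does not change $G$, by the dilaton equation. So assume that this term is $1$. Define $C(s)$ by multiplying the degree-$k$ part of $C$ by $s^k$.

Factor
$$C(s)M(\tau)=M_-(s)B(s),$$
where $M_-=1+O(1/z)$ and $B(s)$ is a power series in $z$. This factorization is evident at $Q=\theta=0$. It lifts uniquely order by order, with coefficients polynomial in $s$. By uniqueness, $B(s)$ is unitary. Define $\tau'(s)$ by $M_-1=1-\tau'(s)/z+\cdots$, and put
$$G(s)=B(s)^\sharp\Omega^Y_{\tau'(s)}[B(s)u]=\sum_{k\ge0}s^kG_k.$$
Each coefficient of $G(s)$ is polynomial in $s$. We have $G(1)=G$ and $G_0=\Omega^Y_\tau[u]$.

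Let $\delta=z\partial_z+E+\operatorname{ad}\mu-s\partial_s$. Then $\delta C(s)=0$, and $C(s)$ commutes with $c_1$. So (4.3) gives
$$M_-^{-1}(\delta M_-+c_1M_-/z)=-(\delta B(s))B(s)^{-1}.$$
The left side is $O(1/z)$ and the right side is a power series, so both vanish. Thus the hypotheses of (H) hold with $E-s\partial_s$ on the source. This gives $\mathcal HG_k=kG_k$.

If $\mathcal HG\doteq0$, then $\sum_kk^mG_k\doteq0$ for every $m\ge1$. Hence $G_k\doteq0$ for $k>0$. ∎

## 5. Proof of Theorem 3

Let $\tilde u-1$ be formal, and put
$$\Omega'=(\Psi^{-1})^\sharp\Omega^{\tilde X}_{\tilde\tau}[\tilde u].$$
Regard it as a function of the coordinates $\tau_j$ and $u_j=\Psi_j\tilde u$. By (Ir1) and (H), $\mathcal H\Omega'=0$. We prove
$$\Omega'\doteq\bigoplus_j\Omega^{Y_j}_{\tau_j}[u_j].\tag{5.1}$$
Theorem 3 is the case $\tilde u=1$.

### Step 1. The master space

Let $W=\mathrm{Bl}_{Z\times0}(X\times\mathbf P^1)$, with exceptional divisor $\hat\iota:\hat D=\mathbf P(N\oplus\mathcal O)\to W$. Let $\mathbf C^*$ act with tangent weight $1$ at $0\in\mathbf P^1$. The fixed components are:

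- $Y_\infty=X\times\infty$, with trivial normal bundle of weight $-1$;
- $Y_*=\mathbf P(\mathcal O)\cong Z$, with normal weights $-1$ on $N$ and $1$ on a trivial line;
- the proper transform $\tilde X$ of $X\times0$, with normal weight $1$.

Put $h=[Y_\infty]$ and $p=-[\hat D]$, as equivariant classes. Give $\beta$ the weight $Q^\beta x^{h\cdot\beta}y^{p\cdot\beta}$. The weights of Proposition 6 on the fixed components are then $Q^\beta$, $(-1)^{\rho\cdot\beta}Q^\beta$, and those of $\tilde X$ with $q=y$.

Write $\sigma=(\tau_\infty,\tau_*,\tilde\sigma)$ and $A=(A_\infty,A_*,\tilde A)$. Substitute
$$q=y,\qquad\tilde\tau=\tilde\sigma,\qquad\tilde u=\tilde Au.$$
The coefficients will lie in $L[[x,Q,\theta]]$, where $L$ is the field of Puiseux series in $y$.

We check that this substitution is defined and loses nothing. At $Q=x=\theta=0$, the series $\tilde\sigma$ and $\tilde A1$ are power series in $y$, with constant terms $c$ and $\Gamma_+$. The $H^0$-coordinate of $\tilde\tau$ only shifts the $\tau_j$ by a scalar. All other even coordinates of $\tilde\tau$ and $\tilde u-1$ have degree at most zero. Those of degree zero are translated by multiples of $y$. By homogeneity, each power of a coordinate of negative degree brings a proportional positive power of $q$.

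So the substitution converges $y$-adically and is undone by the opposite translation. It suffices to check each component of (5.1) after substitution, and we may set $x=0$ when doing so.

Put $A_j=\Psi_j\tilde A$ and $\mathbf A=(A_c)$, where the *blocks* $c$ run over $\infty,*,0,\dots,r-1$. Then $\mathbf A$ is flat, and
$$\Theta:=(\mathbf A^{-1})^\sharp\Omega^W_\theta[u]\ \doteq\ \Omega^X_{\tau_\infty}[A_\infty u]\oplus\Omega^Z_{\tau_*}[A_*u]\oplus\Omega'.\tag{5.2}$$

Modulo $z$, flatness gives an algebra isomorphism $(\kappa_c):QH(W)\to\prod_cQH(Y_c)$ with
$$A_c(0)(v*w)=\kappa_c(v)*A_c(0)w.$$
Each factor is local, since it is classical at $Q=0$. So the blocks correspond to the primitive idempotents $e_c$ of $QH(W)$.

### Step 2. The blocks at $Q=\theta=0$

Let $P_c$ be the $H^0$-part of $\kappa_c(p)$.

**The blocks with $Y_c=Z$.** Set $x=0$. Every nonconstant curve then lies in a fibre of $\hat D\to Z$.

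Restricting $\Gamma M_W1=M_F(\sigma)A1$ to a point of $\tilde X\setminus D$ shows that $\tilde\sigma$ has no $H^0$-part. By (Ir2) and homogeneity, the $H^2$-part of each $\tau_c$ tends to zero with $y$. Flatness along $y\partial_y$ gives
$$\kappa_*(p)=-1+y\partial_y\tau_*,\qquad\kappa_j(p)=y\partial_y\tau_j-\frac{\rho}{r-1}\quad(j\ge1).\tag{5.3}$$
Hence $P_*\to-1$ and $P_j/\zeta_j\to1$ as $y\to0$. These $r$ values are distinct and nonzero.

By the projection formula, the fundamental solutions and quantum multiplications of $W$ and $\tilde X$ are compatible, under restriction, with $H^*(Z)$-linear operators on the cohomology of $\hat D$ and $D$. Equation (4.2) extends the linearity in (Ir2) to all $\tilde\tau$ at $Q=0$. By Proposition 6, each $A_c$ is therefore restriction to $\hat D$ followed by an $H^*(Z)$-linear map. Moreover $A_c(0)\hat\iota_*1=-\kappa_c(p)A_c(0)1$ is a unit. Thus
$$A_c\hat\iota_*\ \text{ is $H^*(Z)$-linear and surjective.}\tag{5.4}$$

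Let $\bar U$ be the operator on the cohomology of $\hat D$ induced by $p*$. The degree-$d$ correction to $\bar U(p^k)$ is $p$ times an equivariant class of degree $k-rd$. There is one line through two points of $\mathbf P^r$, and $\hat D$ has normal class $-p$. Therefore
$$\bar U^k1=p^k\quad(k\le r),\qquad\bar U^{r+1}1=p^{r+1}-yp.$$
So $\bar U$ is annihilated by the polynomial
$$(t^r+\rho t^{r-1}+\dots+c_r(N))(t+1)+yt.$$
By (5.4), so is $\kappa_c(p)$.

Write $\epsilon_c$ for the $H^2$-part of $\kappa_c(p)$. The $H^0$- and $H^2$-parts of this relation give
$$P_c^{\,r-1}(P_c+1)=-y,\qquad\epsilon_c=-\rho\,y\partial_y\log P_c.\tag{5.5}$$
Absorb the $H^2$-part of $\tau_c^\circ$ into the weights, and call the new weights $\chi_c(\beta)Q^\beta$. By (5.3), $y\partial_y\log\chi_c(\beta)=\epsilon_c\cdot\beta$. Integrating and letting $y\to0$ gives
$$\chi_c(\beta)=P_c^{-\rho\cdot\beta}.\tag{5.6}$$

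**The blocks with $Y_c=X$.** Now keep $x$. All curves are contracted by $W\to X$. The same argument shows that
$$A_\infty\text{ and }A_0\text{ are $H^*(X)$-linear and surjective.}\tag{5.7}$$

Put $\bar H=H^*(X)/\iota_*H^*(Z)$. Since $r\ge2$, it has the same $H^2$ as $X$. Restriction to $(X\setminus Z)\times\mathbf P^1$ is a surjection of $H^*(X)$-algebras
$$QH(W)\to\bar H[h]/(h(h+1)-x),\qquad p\mapsto0.$$
The two local factors of the target must come from the blocks $\infty$ and $0$, because all other $P_c$ are nonzero. Hence $P_\infty=P_0=0$, and the eigenvalues of $h$ on these two blocks are the roots of $h(h+1)=x$.

It also follows that $\kappa_c(h)$ and $\kappa_c(p)$ have no $H^2$-part for $c=\infty,0$. By flatness, the $H^2$-part of $\tau_c^\circ$ is independent of $x$ and $y$. Setting $x=0$ and letting $y\to0$ shows that it vanishes. So both blocks have the weights $Q^\beta$.

### Step 3. Field automorphisms

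Use a homogeneous $\mathbf C[\lambda]$-basis of $H^*_{\mathbf C^*}(W)$. The invariants of $W$ are polynomial in $\lambda$, and $c_1(W)=c_1(X)+2h+rp$ on curve classes. So each coefficient of $\Omega^W_\theta[u]$, as a series in $Q,\theta,u-1$, lies in the ring
$$\mathcal R=\Big\{\sum c_{ab}x^ay^b\in\mathbf C((y))[[x]]\ :\ 2a+rb\text{ is bounded above on the support}\Big\}.$$

For each $j$ we choose a field $K$, a block $c\in\{\infty,*\}$ with $Y_c\cong Y_j$, and an automorphism $\gamma$ of $K$. Acting coefficientwise on $K[[Q,\theta]]$, it will fix $\Omega^W$ and satisfy $\gamma e_c=e_j$.

*The case $j\ge1$.* Set $x=0$, and take $K=L$ and $c=*$. The coefficients of $\Omega^W$ lie in $\mathbf C(y)$. The polynomial $t^{r-1}(t+1)+y$ is irreducible over $\mathbf C(y)$, and $L$ is algebraically closed. So some automorphism $\gamma$ of $L$ over $\mathbf C(y)$ sends $P_*$ to $P_j$. Then $\gamma e_*=e_j$. By (5.6), also $\gamma\chi_*=\chi_j$.

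*The case $j=0$.* Take for $K$ an algebraic closure of $L((x))$, and take $c=\infty$. The ring $\mathcal R$ also embeds in $\mathbf C(x)((y^{-1}))$, where $1+4x$ is not a square. So some automorphism $\gamma$ of $K$ over $\operatorname{Frac}\mathcal R$ exchanges the roots of $h(h+1)=x$. Then $\gamma e_\infty=e_0$, and the weights again agree.

### Step 4. Conclusion

Put $\mathbf B=\gamma(\mathbf A)\mathbf A^{-1}$. It is unitary and flat in the $Q$ and $\theta$ directions. Since $\gamma$ fixes $\Omega^W$, (1.1) gives
$$\Theta=\mathbf B^\sharp(\gamma\Theta).\tag{5.8}$$

Let $S$ be a component of $\mathbf B$ from the block of $e_a$ to the block of an idempotent $\gamma e_b\ne e_a$. Flatness along the vector field $e_a$ in the $\theta$ directions reads $z\partial_{e_a}S=-S$. Comparing lowest powers of $z$ gives $S=0$. Thus $\mathbf B$ respects the blocks. In particular, $\gamma A_c=BA_j$ for a unitary flat $B$.

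By (5.2), the block $c$ is a direct summand of $\Theta$. By (5.8), the block $j$ is therefore a direct summand of $\Theta$, and hence of $\Omega'$. This summand is
$$G=B^\sharp\,\gamma\big(\Omega^{Y_c}_{\tau_c}[A_cu]\big)=B^\sharp\Omega^{Y_j}_{\gamma\tau_c}[Bu_j].$$
Here the $H^2$-parts of $\tau_c^\circ$ and $\tau_j^\circ$ have been absorbed into the weights, as in Step 2. Each coefficient is then a rational function of finitely many of the data, so $\gamma$ can be applied to the arguments. The weights match by Step 3.

By (5.4) or (5.7), $B^\circ$ is $H^*(Y_j)$-linear. Since $\mathcal H\Omega'=0$, we have $\mathcal HG\doteq0$. Lemma 7 gives $G\doteq\Omega^{Y_j}_{\tau_j}[u_j]$.

This holds for every $j$, which proves (5.1). The statement about potentials follows from Givental's graph expansion of a quantized operator [G1]. ∎

## 6. Proof of Corollary 4

Now let $\mu$ act on $H^{a,b}(Y)$ by $a-\frac12\dim Y$, and use this Hodge degree in $E$. Put
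$$\ell_{-1}=z^{-1},\qquad\ell_0=z\partial_z+\tfrac12+\mu+\frac{E*_\tau}z,\qquad\ell_m=\ell_0(z\ell_0)^m.$$
The Virasoro operators $L_m$ are the quantizations of the same expressions with $c_1\cup$ in place of $E*_\tau$, with a constant added to $L_0$. The conjecture says that they kill the total descendant potential.

It suffices that this potential be an eigenvector of all the $L_m$. Indeed, the eigenvalues would define a character of the Lie algebra spanned by the $L_m$ for $m\ge-1$, and that algebra is perfect.

Quantization commutes with conjugation up to scalars [G1; CGT, §1.5]. By the ancestor–descendant relation, the conjecture for $Y$ is therefore equivalent to the statement that $\mathcal A_Y(\tau)$ is an eigenvector of every $\hat\ell_m$.

By (Ir1), $\Psi$ intertwines the connections in the $z$ direction. Hodge equivariance and flatness give the same statement for the Hodge grading. So $\Psi$ intertwines the $\ell_m$. By Theorem 3, $\mathcal A_{\tilde X}$ is a common eigenvector if and only if $\prod_j\mathcal A_{Y_j}$ is. The factors depend on separate variables, so this holds if and only if each factor is a common eigenvector.

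The base points and weights in these factors lose no information. The coefficient of a curve class $\beta$ is rational in $u$, and is $e^{\tau\cdot\beta}$ times a polynomial in the other coordinates of $\tau$. These exponentials separate the curve classes. This proves the first assertion.

By weak factorization [AKMW], birational smooth projective varieties of dimension at most three are connected by blow-ups and blow-downs with points and smooth curves as centres. The conjecture holds for these centres [Ko, OP], and for $\mathbf P^3$ [G1]. This proves the assertions in dimension at most three.

Finally, every smooth projective $Z$ is the centre of a blow-up of a projective space, and that blow-up is rational. ∎
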